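\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Construction}[Theorem]{Construction}

\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\Perf}{\operatorname{Perf}}
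\newcommand{\Coh}{\operatorname{Coh}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Fun}{\operatorname{Fun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Gl}{\operatorname{Gl}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ST}{\operatorname{\mathcal{S}t}}

\begin{document}

\title{On the geometricity of smooth and proper categories and their D-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Gauss--Manin connection of a smooth projective family underlies a polarizable variation of Hodge structures. Getzler \cite{Get} defined a noncommutative counterpart of the connection, and Iwanari \cite{Iw} attaches a Morita invariant $D$-module to any family of stable $\infty$-categories. These constructions provide neither a lattice nor a polarization.

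The standard way to obtain both is to embed the category into $\Perf(Y)$ for a smooth projective variety $Y$; see \cite[Section 5]{Per}. Following Orlov \cite{Or}, we call a smooth and proper category \emph{geometric} if it admits such an embedding. Orlov asked whether every smooth and proper category is geometric. The question arises already for categories built from coherent sheaves, such as noncommutative crepant resolutions or semiorthogonal components attached to singular Artin stacks.

We give a necessary and sufficient condition for geometricity, and we verify it for all these categories.

\begin{Theorem}\label{main}
Let $\C$ be a smooth and proper category over a field $k$. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] $\C$ is geometric.
\item[(b)] The identity functor of $\C$ factors through $\Perf(Y)$ for some smooth projective $Y$.
\item[(c)] The noncommutative Chow motive of $\C$ is a direct summand of that of a smooth projective variety.
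\end{enumerate}
If $k$ has characteristic zero, they are also equivalent to the following.
\begin{enumerate}
\item[(d)] The identity functor of $\C$ factors through the category $\Coh(\Z,\B)$ of bounded coherent complexes of $\B$-modules. Here $\Z$ is some (derived) algebraic stack of finite type with affine diagonal, and $\B$ is some coherent sheaf of algebras on $\Z$.
\end{enumerate}
\end{Theorem}

Condition (c) is one equation in $K_0(\C^{op}\otimes\C)$. In particular, geometricity depends only on the motive. In (d), the stack may be singular, nonreduced and nonproper, and it may have infinite stabilizers. Thus in characteristic zero \emph{every smooth and proper semiorthogonal component of $\Coh(\Z,\B)$ is geometric}. This applies to
\begin{itemize}
\item sheaves of algebras of finite global dimension on proper schemes, including noncommutative crepant resolutions;
\item smooth subcategories of perfect complexes on stacks with proper good moduli spaces;
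\item the smooth and proper quasi-BPS categories of K3 surfaces of P\u{a}durariu and Toda \cite{PT}.
\end{itemize}
Over $\mathbb{C}$, these categories therefore satisfy Blanc's lattice conjecture \cite{Bl} and carry pure polarizable Hodge structures. In families, their $D$-modules are generically direct summands of those of smooth projective morphisms (Theorem~\ref{dmod}).

The proof has two parts.

\vspace{2mm}

(I) \emph{Gluing along functors.}
We use two constructions. The first shows that if two functors factor through $\D_1$ and $\D_2$, then the cone of any natural transformation between them factors through a gluing of $\D_1$ and $\D_2$. With Thomason's theorem on dense subcategories, it lifts an equation in $K_0$ to a factorization of the identity functor. The second shows that a retract of $\D$ embeds \emph{fully faithfully} into a gluing of two copies of $\D$.

\vspace{2mm}

(II) \emph{D\'evissage of kernels.}
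Every coherent complex on a product of two stacks is a finite extension of convolutions over smooth projective varieties. No direct summands are needed, and this is what allows us to apply (I). The varieties are compactified Severi--Brauer schemes, attached to simple modules at generic points.

\vspace{2mm}

We do not decide whether the conditions of Theorem~\ref{main} hold for all smooth and proper categories, and we do not prove the lattice conjecture in general. For an arbitrary smooth and proper category we prove a weaker statement: it is a retract of a \emph{thick subcategory} of $\Perf(Y)$ (Theorem~\ref{thick}).

\vspace{2mm}

\emph{Related works.}
We rely on Orlov's theorem that geometric categories are stable under gluing \cite{Or}. Orlov applied it to finite-dimensional algebras of finite global dimension. Bergh, Lunts and Schn\"urer applied it to smooth and proper Deligne--Mumford stacks in characteristic zero \cite{BLS}.

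The closest precedent of (I) is Efimov's work on the Wall obstruction \cite{Ef2}. He shows that a smooth and proper category embeds into one with a full exceptional collection exactly when the class of its diagonal is a sum of external products. This is the case $\fB=\{\Perf_k\}$ of Theorem~\ref{criterion}, and the idea of applying Thomason's theorem to the diagonal is his. For semiorthogonal components of $\Coh(Z)$ with $Z$ a separated scheme, geometricity also follows from his smooth compactification of $\Coh(Z)$ \cite{Ef1}.

Inductions through generic points, as in (II), were used to prove generation and smoothness theorems in \cite{DG}, \cite{ELS}. Those theorems allow direct summands, which would not suffice here.

\vspace{2mm}

\emph{Organization.}
Sections 2 and 3 fix the terminology and state the results that we quote. Section 4 carries out (I) and proves the equivalence of (a), (b) and (c). Section 5 carries out (II) and treats (d). Section 6 draws the consequences for Hodge structures and $D$-modules.

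\section{Notation and Convention}

Let $k$ be a field. Unless stated otherwise, a \emph{category} is an object of $\ST_k$, that is, a small idempotent-complete $k$-linear stable $\infty$-category. Functors are exact and $k$-linear.

\begin{itemize}
\item $\Hom(x,y)$ is the mapping complex, and $\Fun(\C,\D)$ is the category of functors.
\item $\C\otimes\D$ is the tensor product in $\ST_k$. As a thick subcategory of itself, it is generated by the objects $c\boxtimes d$.
\item A \emph{stable subcategory} is a full subcategory containing $0$ and closed under equivalences, shifts and cones. It is \emph{thick} if it is also closed under direct summands.
\item $\C$ is a \emph{retract} of $\D$ if there are functors $i:\C\to\D$ and $q:\D\to\C$ with $qi\simeq\id$. The functor $i$ need not be full. A component of a semiorthogonal decomposition is a retract.
\item A \emph{smooth projective variety} is a smooth projective $k$-scheme, possibly disconnected. The letter $Y$ always denotes one.
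\end{itemize}

\section{Preliminaries}

\subsection{Smooth and proper categories}\label{dual}
A category is proper if its mapping complexes are perfect over $k$. It is smooth if its diagonal bimodule is perfect. A smooth and proper category $\C$ is dualizable with dual $\C^{op}$ (see \cite{TV}, \cite{CT}). Thus there is an equivalence, natural in $\D\in\ST_k$,
\begin{equation}\label{kernel}
\C^{op}\otimes\D\simeq\Fun(\C,\D),\qquad c\boxtimes d\mapsto\Hom(c,-)\otimes d.
\end{equation}
In particular, every functor $\C^{op}\to\Perf_k$ is representable. Hence $i:\C\to\D$ has a right adjoint whenever all the complexes $\Hom(ic,d)$ are perfect. If $\D$ is proper, then $i$ has both adjoints, so a fully faithful $i$ has admissible image.

Noncommutative Chow motives $U(\C)$ are defined by
\[
\Hom(U(\C),U(\D))=K_0(\Fun(\C,\D))
\]
for smooth and proper $\C$ and $\D$. The coefficients are integral. The functor $U$ turns semiorthogonal decompositions into direct sums.

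\subsection{The theorems of Orlov and Thomason}

\begin{Theorem}[{\cite[Section 3, Theorems 4.15 and 5.8]{Or}}]\label{orlov}
Let $\D$ be a proper category with a finite semiorthogonal decomposition into smooth and proper components. Then $\D$ is smooth. If the components are geometric, then $\D$ is geometric. If they are all equivalent to $\Perf_k$, then $\D$ embeds fully faithfully into $\Perf(Y)$ with $Y$ rational.
\end{Theorem}

\begin{Theorem}[{\cite[Theorem 2.1]{Th}}]\label{thomason}
Let $\F\subset\T$ be a stable subcategory such that every object of $\T$ is a direct summand of an object of $\F$. Then an object of $\T$ lies in $\F$ if and only if its class lies in the image of $K_0(\F)\to K_0(\T)$.
\end{Theorem}

\section{Gluing along functors}

In this section $k$ is arbitrary. The main result is Theorem~\ref{criterion}.

\subsection{}

\begin{Construction}\label{gl}
Let $\mu:\D_2\to\D_1$ be a functor between smooth and proper categories. Put
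\[
\Gl(\mu)=\Fun(\Delta^1,\D_1)\times_{\D_1}\D_2 .
\]
Its objects are triples $(d_1,d_2,\phi:d_1\to\mu d_2)$. The mapping complex from $(d_1,d_2,\phi)$ to $(d_1',d_2',\phi')$ is the fiber of
\begin{equation}\label{homgl}
\Hom(d_1,d_1')\oplus\Hom(d_2,d_2')\longrightarrow\Hom(d_1,\mu d_2'),\qquad (f,g)\mapsto\phi'f-\mu(g)\phi .
\end{equation}
Hence $\Gl(\mu)$ is proper. The cofiber sequences
\[
(0,d_2,0)\to(d_1,d_2,\phi)\to(d_1,0,0)
\]
give a semiorthogonal decomposition with components $\D_1$ and $\D_2$. By Theorem~\ref{orlov}, $\Gl(\mu)$ is smooth.
\end{Construction}

\begin{Lemma}\label{cone}
Let $\C$, $\D_1$, $\D_2$ be smooth and proper. Let $\E$ be a $k$-linear stable $\infty$-category, not necessarily small. Suppose we are given functors $i_a:\C\to\D_a$ and $q_a:\D_a\to\E$ for $a=1,2$, and a natural transformation $\alpha:q_1i_1\to q_2i_2$. Then the cone of $\alpha$ factors through $\Gl(\mu)$ for some $\mu:\D_2\to\D_1$.
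\end{Lemma}

\begin{proof}
Let $r$ be the right adjoint of $i_2$, with unit $\eta$ and counit $\epsilon$. Put $\mu=i_1r$, and let $\beta$ be the composite
\[
q_1\mu=q_1i_1r\xrightarrow{\ \alpha r\ }q_2i_2r\xrightarrow{\ q_2\epsilon\ }q_2 .
\]
Define $j:\C\to\Gl(\mu)$ and $q:\Gl(\mu)\to\E$ by
\[
j(c)=(i_1c,\ i_2c,\ i_1\eta_c),\qquad
q(d_1,d_2,\phi)=\operatorname{Cone}\bigl(\beta_{d_2}\circ q_1\phi:q_1d_1\to q_2d_2\bigr).
\]
Then $qj$ is the cone of the natural transformation
\[
q_2\epsilon i_2\circ\alpha ri_2\circ q_1i_1\eta\ \simeq\ q_2\epsilon i_2\circ q_2i_2\eta\circ\alpha\ \simeq\ \alpha .
\]
The first homotopy is the naturality of $\alpha$, and the second is a triangle identity.
\end{proof}

\begin{Proposition}\label{retract}
Let $\C$ and $\D$ be smooth and proper, and suppose that $\C$ is a retract of $\D$. Then there are an endofunctor $\mu$ of $\D$ and a fully faithful functor $\C\to\Gl(\mu)$.
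\end{Proposition}

\begin{proof}
Choose $i:\C\to\D$, $q:\D\to\C$ and an equivalence $\theta:qi\to\id$. Let $i^R$ and $q^R$ be the right adjoints. Let $iq\to q^Rq$ be adjoint to $\theta q:qiq\to q$. Let $q^Ri^R\to q^Rq$ be obtained by applying $q^R$ to the composite $i^R\simeq qii^R\to q$. Define
\[
\mu=iq\times_{q^Rq}q^Ri^R .
\]
By adjunction, we have
\begin{equation}\label{mu}
\Hom(d,\mu d')\simeq\Hom(d,iqd')\times_{\Hom(qd,qd')}\Hom(iqd,d'),
\end{equation}
naturally in $d$ and $d'$. Both maps to $\Hom(qd,qd')$ are given by applying $q$ and using $\theta$.

The same formula describes the natural transformations $i\to\mu i$. Consider
\[
i\theta^{-1}:i\to iqi,\qquad i\theta:iqi\to i .
\]
Naturality and invertibility of $\theta$ give $\theta qi\simeq qi\theta$. So both transformations map to the homotopy class of the identity of $qi$. We may therefore choose $\phi:i\to\mu i$ with these two components. Define $j:\C\to\Gl(\mu)$ by $j(c)=(ic,ic,\phi_c)$.

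We check full faithfulness on cohomology groups. Fix $c,c'\in\C$ and put
\[
H_0=H^*\Hom(c,c'),\qquad H=H^*\Hom(ic,ic').
\]
The functors induce maps $i:H_0\to H$ and $q:H\to H_0$ with $qi=\id$. Thus $H=H_0\oplus N$, where $N=\ker q$. Since $q$ is surjective, (\ref{mu}) gives
\[
H^*\Hom(ic,\mu ic')=H\times_{H_0}H=H_0\oplus N\oplus N .
\]
By the naturality of (\ref{mu}), for $f,g\in H$ we have
\[
\phi_{c'}f=(f,\,iqf),\qquad \mu(g)\phi_c=(iqg,\,g)
\]
in $H\times_{H_0}H$. Write $f=(a,u)$ and $g=(b,v)$ in $H_0\oplus N$. On cohomology, the map (\ref{homgl}) becomes
\[
((a,u),(b,v))\longmapsto(a-b,\ u,\ -v).
\]
It is surjective, and its kernel is $\{((a,0),(a,0))\mid a\in H_0\}$. Hence $j$ induces an isomorphism $H_0\to H^*\Hom(jc,jc')$.
\end{proof}

\subsection{}

\begin{Definition}\label{glued}
Let $\fB$ be a class of smooth and proper categories containing $\Perf_k$. A category is \emph{glued from $\fB$} if it is proper and has a finite semiorthogonal decomposition whose components are equivalent to members of $\fB$.

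For smooth and proper $\C$, let $\F_{\fB}(\C)\subset\Fun(\C,\C)$ consist of the functors that factor through a category glued from $\fB$. It is a stable subcategory by Lemma~\ref{cone}. When $\fB$ consists of all the categories $\Perf(Y)$, we write $\F_{\mathrm{geo}}(\C)$.
\end{Definition}

\begin{Theorem}\label{criterion}
For a smooth and proper category $\C$, the following are equivalent.
\begin{enumerate}
\item $\C$ embeds fully faithfully into a category glued from $\fB$.
\item $\id_\C\in\F_{\fB}(\C)$.
\item $U(\C)$ is a direct summand of $U(\D_1)\oplus\dots\oplus U(\D_n)$ for some $\D_a\in\fB$.
\end{enumerate}
\end{Theorem}

\begin{proof}
A fully faithful functor as in (1) has a right adjoint, which is a left inverse. So (1) implies (2). Proposition~\ref{retract} gives the converse. Additivity of $U$ shows that (2) implies (3).

Assume (3). Every element of the Grothendieck group of a stable category is the class of an object. Hence there are functors $i_a:\C\to\D_a$ and $q_a:\D_a\to\C$ such that
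\[
[\id_\C]=\sum_a[q_ai_a]\quad\text{in }K_0(\Fun(\C,\C)).
\]
The functors $\Hom(c,-)\otimes c'$ factor through $\Perf_k$, so they lie in $\F_{\fB}(\C)$. By (\ref{kernel}), every object of $\Fun(\C,\C)$ is therefore a summand of an object of $\F_{\fB}(\C)$. Each $q_ai_a$ lies in $\F_{\fB}(\C)$, and Theorem~\ref{thomason} gives (2).
\end{proof}

\begin{proof}[Proof of the equivalence of (a), (b), (c) in Theorem~\ref{main}]
The right adjoint of an embedding shows that (a) implies (b). Clearly (b) implies (c). If (c) holds, Theorem~\ref{criterion} embeds $\C$ into a category glued from categories $\Perf(Y)$. That category is geometric by Theorem~\ref{orlov}.
\end{proof}

The same argument proves the following implication, which we use in Section 5:
\begin{equation}\label{geo}
\id_\C\in\F_{\mathrm{geo}}(\C)\ \Longrightarrow\ \C\text{ is geometric.}
\end{equation}

Let $U^{loc}$ denote the universal localizing invariant over $k$. The next result says that for categories whose motive is a mixed motive of varieties, negative $K$-theory is the only obstruction.

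\begin{Corollary}
A smooth and proper category $\C$ is geometric if and only if the following two conditions hold.
\begin{enumerate}
\item $U^{loc}(\C)$ lies in the thick subcategory generated by the objects $U^{loc}(\Perf(Y))$.
\item $K_{-n}(\C\otimes\Perf(Y))=K_{-n}(\C^{op}\otimes\Perf(Y))=0$ for all $Y$ and all $n>0$.
\end{enumerate}
\end{Corollary}

\begin{proof}
The conditions are necessary because regular schemes have no negative $K$-groups. For the converse, recall from \cite{CT} that
\[
\Hom(U^{loc}(\D),U^{loc}(\D')[n])=K_{-n}(\D^{op}\otimes\D')
\]
in the homotopy category whenever $\D$ is smooth and proper. Hence the additive category $\mathcal{H}$ of the objects $U^{loc}(\Perf(Y))$ satisfies $\Hom(\mathcal{H},\mathcal{H}[n])=0$ for $n>0$.

By Bondarko's theorem \cite[Sections 4.3 and 5.2]{Bo}, its thick envelope has a bounded weight structure whose heart consists of the summands of objects of $\mathcal{H}$. An object $M$ lies in this heart exactly when $\Hom(\mathcal{H},M[n])=\Hom(M,\mathcal{H}[n])=0$ for all $n>0$. So (1) and (2) imply condition (c) of Theorem~\ref{main}.
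\end{proof}

\subsection{}
Without any hypothesis on the motive, Lemma~\ref{cone} still gives the following.

\begin{Theorem}\label{thick}
Every smooth and proper category $\C$ is a retract of a thick subcategory of $\Perf(Y)$ for some smooth projective rational variety $Y$.
\end{Theorem}

\begin{proof}
Take $\fB=\{\Perf_k\}$. As in the proof of Theorem~\ref{criterion}, $\id_\C$ is a summand of a functor $P=qi$, where $i:\C\to\D$ and $\D$ is glued from $\fB$. Let $e$ be the corresponding idempotent of $P$.

Regard $q$ as taking values in $\Ind(\C)$. The inclusion $\iota:\C\to\Ind(\C)$ is the colimit of $P\xrightarrow{e}P\xrightarrow{e}\cdots$. Hence it is the cone of an endomorphism of
\[
\textstyle\bigoplus_{\mathbb{N}}P=\bigl(\bigoplus_{\mathbb{N}}q\bigr)\circ i .
\]
By Lemma~\ref{cone}, we have $\iota\simeq q'j$ with $j:\C\to\D'$, $q':\D'\to\Ind(\C)$, and $\D'$ glued from $\fB$. The functor $q'$ maps the thick subcategory $\T\subset\D'$ generated by $j(\C)$ into $\C$. So $\C$ is a retract of $\T$. Finally, Theorem~\ref{orlov} embeds $\D'$ into $\Perf(Y)$ with $Y$ rational.
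\end{proof}

\section{D\'evissage of kernels on algebraic stacks}

From now on $k$ has characteristic zero. We prove that (d) implies (a). The converse is clear, since $\Perf(Y)=\Coh(Y)$.

\subsection{}

\begin{Definition}
A \emph{pair} $\bZ=(\Z,\B)$ consists of
\begin{itemize}
\item a quasi-compact derived algebraic stack $\Z$ with affine diagonal, locally almost of finite type over $k$;
\item a connective quasi-coherent associative $\OO_\Z$-algebra $\B$ with coherent cohomology sheaves.
\end{itemize}
Let $\Coh(\bZ)$ be the category of left $\B$-modules with bounded coherent cohomology. This is the precise meaning of the category in Theorem~\ref{main}(d). It has a bounded $t$-structure. The heart $\coh(\bZ)$ consists of the coherent $H^0(\B)$-modules on the classical truncation of $\Z$.

We put $\bZ^{op}=(\Z,\B^{op})$. For a second pair $\bX=(\X,\A)$, we put $\bX\times\bZ=(\X\times\Z,\A\boxtimes\B)$. Unmarked products are over $k$, and $Y$ stands for the pair $(Y,\OO_Y)$.
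\end{Definition}

\begin{Construction}
For $\K\in\Coh(\bX\times Y)$ and $\M\in\Coh(Y\times\bZ)$, define the \emph{convolution}
\[
\K*\M=\pr_{13*}(\pr_{12}^*\K\otimes\pr_{23}^*\M)\in\Coh(\bX\times\bZ).
\]
All functors here are derived. The tensor product is bounded, because it is the pullback of $\K\boxtimes\M$ along the diagonal of the smooth variety $Y$. The pushforward is coherent, because $Y$ is projective.

Let $\Phi_\M:\Perf(Y)\to\Coh(\bZ)$ be the integral transform with kernel $\M$. The projection formula gives a natural equivalence
\begin{equation}\label{proj}
(F\boxtimes E)*\M\simeq F\boxtimes\Phi_\M(E).
\end{equation}
\end{Construction}

\begin{Lemma}\label{kunneth}
Let $\bX$ and $\bZ$ be pairs.
\begin{enumerate}
\item There is an equivalence $\Coh(\bZ^{op})\simeq\Coh(\bZ)^{op}$.
\item The functor $\boxtimes:\Coh(\bX)\otimes\Coh(\bZ)\to\Coh(\bX\times\bZ)$ is fully faithful.
\item The functor $\boxtimes:\Coh(\bX)\otimes\Perf(Y)\to\Coh(\bX\times Y)$ is an equivalence. Under it, the functor $-*\M$ becomes $\boxtimes\circ(\id\otimes\Phi_\M)$.
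\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Serre duality $\mathcal{H}om_{\OO}(-,\omega_\Z)$ is an anti-involution of $\Coh(\Z)$ \cite[Section 4.4]{DG}. It exchanges left and right $\B$-modules. The biduality map is $\B$-linear, and it is an equivalence on underlying complexes.

(2) We must show that
\[
\Hom(F,G)\otimes\Hom(F',G')\longrightarrow\Hom(F\boxtimes F',G\boxtimes G')
\]
is an equivalence. Suppose first that $\X$ and $\Z$ are affine. The claim is clear when $F$ and $F'$ are perfect. In general they have bounded above resolutions with finitely many free cells in each degree. As $G$ and $G'$ are bounded, each cohomology group of either side is computed by finite skeleta of these resolutions.

For general stacks, choose smooth affine atlases. Their \v{C}ech nerves are affine. The mapping complexes are then totalizations of cosimplicial complexes whose cohomological degrees are uniformly bounded below. Tensor products over $k$ commute with such totalizations, so the claim follows from the affine case.

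(3) By (2), the essential image is a thick subcategory. The sheaf $\OO_\Delta$ lies in the thick subcategory of $\Perf(Y\times Y)$ generated by the objects $E\boxtimes E'$. Hence $\K\simeq\K*\OO_\Delta$ lies in the thick subcategory generated by the objects
\[
\K*(E\boxtimes E')\simeq\pr_{1*}(\K\otimes \pr_2^*E)\boxtimes E' .
\]
This proves essential surjectivity. The last assertion follows from (\ref{proj}).
\end{proof}

\subsection{}
We first treat the generic point. In the next two lemmas, $\bX=(\X,\A)$ is a classical pair and $\kappa$ is a finitely generated field over $k$. We let $\G$ be a gerbe of finite type over $\kappa$ with affine diagonal, $\B$ a coherent sheaf of algebras on it, and $\bG=(\G,\B)$.

There is a faithfully flat morphism $\Spec\kappa'\to\G$ with $\kappa'/\kappa$ finite. Pullback along it is exact and faithful. Hence the objects of $\coh(\bG)$ have finite length, and the morphism spaces are finite-dimensional over $\kappa$.

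We will also use the fact that a quasi-coherent module on a noetherian stack is the union of its coherent submodules \cite[Proposition 15.4]{LMB}.

\begin{Lemma}\label{socle}
Every $F\in\coh(\bX\times\bG)$ has a finite filtration with quotients of the form $K\otimes_DM$. Here $M\in\coh(\bG)$ is simple, $D=\End(M)$, and $K$ is a locally finitely generated quasi-coherent $\A\otimes_kD^{op}$-module on $\X$.
\end{Lemma}

\begin{proof}
Since $F$ is noetherian, it suffices to find a nonzero submodule of this form when $F\ne0$.

Let $\Spec R\to\X$ be smooth. The restriction of $F$ to $\Spec R\times\G$ is the same thing as a quasi-coherent $\B$-module $F_R$ on $\G$ with a commuting action of $\A(R)$. For a simple object $M$, let $K(R)$ be the space of $\B$-linear maps $M\to F_R$. It is an $\A(R)\otimes_kD^{op}$-module.

The functor of maps out of $M$ is left exact and commutes with filtered colimits. So $K(R)$ commutes with flat base change in $R$, and it defines a quasi-coherent sheaf $K$ on $\X$.

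The evaluation map $K(R)\otimes_DM\to F_R$ is the inclusion of the $M$-isotypic part of the socle. Thus $K\otimes_DM\to F$ is injective. Distinct submodules of $K(R)$ give distinct submodules of the noetherian module $F|_{\Spec R\times\G}$, so $K(R)$ is finitely generated.

Finally, some $F_R$ is nonzero. It is a union of modules of finite length, so it contains a simple module $M$. For this $M$ we have $K\neq0$.
\end{proof}

\begin{Lemma}\label{sb}
Let $K$, $D$, $M$ be as in Lemma~\ref{socle}. There are a smooth projective $k$-variety $Y$ and modules $\K\in\coh(\bX\times Y)$ and $\M\in\coh(Y\times\bG)$ such that $\K*\M\simeq K\otimes_DM$.
\end{Lemma}

\begin{proof}
The center $L$ of the division algebra $D$ is finite over $\kappa$. Let $P$ be the Severi--Brauer variety of $D$ over $L$. It carries a vector bundle $\V$ with $\End(\V)=D$, namely the tautological bundle or its dual. Over $\overline{L}$, this bundle is a sum of copies of one line bundle on a projective space. Hence
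\begin{equation}\label{endv}
R\Gamma(P,\V\otimes\V^\vee)\simeq D
\end{equation}
as $D$-bimodules.

Spread $P$ out to a smooth projective scheme over a smooth affine $k$-variety with function field $L$. By Hironaka's theorem, the total space has a smooth projective compactification $Y$.

The morphism $P\to Y$ is a quasi-compact flat monomorphism. Coherent modules extend along such a morphism: one takes a sufficiently large coherent submodule of the pushforward. So the coherent module $K\otimes_D\V$ on $\X\times P$ extends to some $\K\in\coh(\bX\times Y)$.

The induced map $P\to Y\times\Spec\kappa$ is a proper monomorphism, hence a closed immersion. Its base change is a closed immersion $\gamma:P\times_\kappa\G\to Y\times\G$. Put
\[
\M=\gamma_*(\V^\vee\otimes_DM).
\]

Let $\pi:\X\times(P\times_\kappa\G)\to\X\times\G$ be the projection. The map from $\X\times(P\times_\kappa\G)$ to $\X\times Y$ is flat. Both $K\otimes_D\V$ and $\V^\vee\otimes_DM$ are flat over $P$, because $D$ is a division algebra. The projection formula for $\gamma$ therefore gives
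\[
\K*\M\simeq R\pi_*\bigl((K\otimes_D\V)\otimes_{\OO_P}(\V^\vee\otimes_DM)\bigr)
\simeq K\otimes_DR\Gamma(P,\V\otimes\V^\vee)\otimes_DM .
\]
Now apply (\ref{endv}).
\end{proof}

\begin{Proposition}\label{devissage}
Let $\bX$ and $\bZ$ be pairs. Let $\T\subset\Coh(\bX\times\bZ)$ be the smallest stable subcategory containing all convolutions over all smooth projective varieties. Then $\T=\Coh(\bX\times\bZ)$. Consequently,
\[
\boxtimes:\Coh(\bX)\otimes\Coh(\bZ)\longrightarrow\Coh(\bX\times\bZ)
\]
is an equivalence.
\end{Proposition}

\begin{proof}
The second assertion follows from the first and Lemma~\ref{kunneth}. For the first, it suffices to show that $\T$ contains the heart.

\emph{Reductions.} Restriction of scalars and pushforward along closed immersions are $t$-exact, and they carry convolutions to convolutions. We may therefore assume that $\bX$ and $\bZ$ are classical.

By noetherian induction, we may assume the assertion for every closed substack $\Z'\subsetneq\Z$, equipped with the restriction of $\B$. Filtering by powers of an ideal, we see that $\T$ contains every coherent module whose set-theoretic support lies in $\X\times\Z'$ for such a $\Z'$. This settles the case where $\Z$ is nonreduced. So let $\Z$ be reduced and nonempty.

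\emph{Passage to a generic point.} A reduced algebraic stack with quasi-compact inertia has a dense open substack which is a gerbe \cite[Tag 06RC]{Stacks}. After shrinking, we obtain a nonempty open $U\subset\Z$ which is a gerbe over an integral affine scheme $U_0$. Let $\kappa$ be the function field of $U_0$. Put $\G=U\times_{U_0}\Spec\kappa$ and $\bG=(\G,\B|_\G)$.

Call $F\in\coh(\bX\times\bZ)$ \emph{negligible} if it vanishes on $\X\times\G$. Since $F$ is coherent and $\X$ is quasi-compact, a negligible module vanishes on $\X\times U'$ for some nonempty open $U'\subset U$. Hence negligible modules lie in $\T$.

The map $j:\X\times\G\to\X\times\Z$ is a quasi-compact flat monomorphism. Suppose that $F$ and $F'$ are coherent and that $j^*F\simeq j^*F'$. Let $F''$ be the sum of their images in the underived pushforward $j_*j^*F$. The maps $F\to F''\leftarrow F'$ have negligible kernels and cokernels. Therefore
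\begin{equation}\label{generic}
j^*F\simeq j^*F'\ \Longrightarrow\ (F\in\T\iff F'\in\T).
\end{equation}

\emph{Conclusion.} Let $F\in\coh(\bX\times\bZ)$. Lemma~\ref{socle} gives a finite filtration of $j^*F$. Taking preimages under $F\to j_*j^*F$ extends it to a filtration of $F$. So we may assume that $j^*F=K\otimes_DM$.

Take $Y$, $\K$ and $\M$ as in Lemma~\ref{sb}. Extend $\M$ to $\widetilde{\M}\in\coh(Y\times\bZ)$, and put $C=\K*\widetilde{\M}\in\T$. Flat base change gives $j^*C\simeq K\otimes_DM$. Thus $H^n(C)$ is negligible for $n\ne0$, and so $H^0(C)\in\T$. Now (\ref{generic}) shows that $F\in\T$.
\end{proof}

\subsection{}

\begin{proof}[Proof that (d) implies (a) in Theorem~\ref{main}]
Let $i:\C\to\Coh(\bZ)$ and $q:\Coh(\bZ)\to\C$ satisfy $qi\simeq\id$. Put $\bX=\bZ^{op}$. By Lemma~\ref{kunneth}(1), $q^{op}$ defines a functor $q':\Coh(\bX)\to\C^{op}$, which has a section. Using Proposition~\ref{devissage} and (\ref{kernel}), we form
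\[
\Psi:\Coh(\bX\times\bZ)\simeq\Coh(\bX)\otimes\Coh(\bZ)\xrightarrow{\ q'\otimes q\ }\C^{op}\otimes\C\simeq\Fun(\C,\C).
\]
This functor also has a section, so it is essentially surjective.

Consider a convolution $\K*\M$ over $Y$. By Lemma~\ref{kunneth}(3), $(q'\otimes\id)(\K)$ is an object of $\C^{op}\otimes\Perf(Y)$, that is, a functor $\C\to\Perf(Y)$. By the same lemma and the naturality of (\ref{kernel}), $\Psi(\K*\M)$ is the composite
\[
\C\xrightarrow{\ (q'\otimes\id)(\K)\ }\Perf(Y)\xrightarrow{\ \Phi_\M\ }\Coh(\bZ)\xrightarrow{\ q\ }\C .
\]
Hence the stable subcategory $\Psi^{-1}(\F_{\mathrm{geo}}(\C))$ contains every convolution. By Proposition~\ref{devissage}, it is all of $\Coh(\bX\times\bZ)$. Thus $\id_\C\in\F_{\mathrm{geo}}(\C)$, and $\C$ is geometric by (\ref{geo}).
\end{proof}

\begin{Corollary}\label{examples}
The following categories are smooth, proper and geometric.
\begin{enumerate}
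\item $\Coh(\Z,\B)$, where $\Z$ is a proper scheme or proper Deligne--Mumford stack over $k$, and $\B$ is a coherent sheaf of algebras which is locally of finite global dimension.
\item Any smooth thick subcategory of $\Perf(\Z)$, where $\Z$ is an algebraic stack of finite type over $k$ with affine diagonal and a proper good moduli space.
\item The reduced quasi-BPS category $\mathbb{T}^\sigma_X(dv_0)^{\mathrm{red}}_w$ of a complex K3 surface $X$. Here $\sigma$ is generic, $v_0$ is primitive with $\langle v_0,v_0\rangle\ge2$, and $\gcd(d,w)=1$.
\end{enumerate}
\end{Corollary}

\begin{proof}
(1) Put $\bZ=(\Z,\B)$. Coherent left and right $\B$-modules are perfect, and coherent sheaves on $\Z$ have finite-dimensional total cohomology. So $\Coh(\bZ)$ is proper.

The diagonal $\delta$ of $\Z$ is finite, so the identity functor has the coherent kernel $\delta_*\B$ on $\bZ^{op}\times\bZ$. By Proposition~\ref{devissage}, this kernel lies in the thick subcategory generated by external products $N\boxtimes N'$. The transform with kernel $N\boxtimes N'$ is $\Hom(N^\vee,-)\otimes N'$, where $N^\vee$ is the $\B$-dual of $N$. Hence the diagonal bimodule is perfect, and $\Coh(\bZ)$ is smooth. Condition (d) holds trivially.

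(2) Let $\C$ be the subcategory. For $c\in\C$ and $F\in\Coh(\Z)$, the complex $\Hom(c,F)=R\Gamma(\Z,c^\vee\otimes F)$ is perfect. Indeed, pushforward to a good moduli space is exact and preserves coherence \cite{Al}. So $\C$ is proper. By Section~\ref{dual}, the inclusion $\C\subset\Coh(\Z)$ has a right adjoint, which gives (d).

(3) By \cite[Section 1.2]{PT}, this category is a semiorthogonal component of $\Coh$ of the reduced moduli stack of $\sigma$-semistable objects. It is smooth and proper by \cite[Theorem 1.2]{PT}. The stack is of finite type with affine diagonal, so (d) holds.
\end{proof}

\section{D-modules}

Let $k=\mathbb{C}$, and let $K^{top}$ denote Blanc's topological $K$-theory \cite{Bl}. We use the following result of Perry \cite[Propositions 5.4 and 5.7]{Per}. Let $f:\mathcal{Y}\to S$ be a smooth proper morphism of complex varieties, and let $\C\subset\Perf(\mathcal{Y})$ be an $S$-linear admissible subcategory. Then $K_t^{top}(\C/S)$ is a local system underlying a canonical variation of Hodge structures of weight $-t$. Rationally, it is a direct summand of $\bigoplus_jR^{2j-t}f_*\mathbb{Q}(j)$. On each fiber, the Chern character identifies its complexification with periodic cyclic homology.

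When $f$ is projective, such a summand is polarizable. Taking $S$ to be a point, we obtain the following case of the lattice conjecture and of the conjecture in \cite[Remark 5.5]{Per}.

\begin{Corollary}
Let $\C$ be a smooth and proper retract of $\Coh(\bZ)$ for a pair $\bZ$ over $\mathbb{C}$, for instance one of the categories in Corollary~\ref{examples}. Then
\[
K_t^{top}(\C)\otimes\mathbb{C}\longrightarrow HP_t(\C)
\]
is an isomorphism, and $K^{top}_t(\C)$ carries a pure polarizable Hodge structure of weight $-t$.
\end{Corollary}

Now let $S$ be a smooth connected complex variety with function field $K$. For a stable $\infty$-category $\C$ over $S$, let $\Omega^\circ(\C)$ be the $2$-periodic $D$-module of \cite[Section 8]{Iw}. It lies over the relative periodic cyclic homology of $\C$.

\begin{Theorem}\label{dmod}
Let $\C$ be smooth and proper over $S$. Suppose that its generic fiber $\C_K$ satisfies one of the conditions of Theorem~\ref{main} over $K$. Then there are a dense open $S'\subset S$ and a smooth projective morphism $f:\mathcal{Y}\to S'$ with the following properties.
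\begin{enumerate}
\item $\C|_{S'}$ is an $S'$-linear admissible subcategory of $\Perf(\mathcal{Y})$.
\item The $D$-module $\Omega^\circ(\C|_{S'})$ is a direct summand of $\Omega^\circ(\Perf(\mathcal{Y}))$.
\item $K_t^{top}(\C|_{S'}/S')$ underlies a polarizable variation of pure Hodge structures. Rationally, it is a direct summand of $\bigoplus_jR^{2j-t}f_*\mathbb{Q}(j)$. In particular, its monodromy representation over $\mathbb{Q}$ is semisimple.
\end{enumerate}
\end{Theorem}

\begin{proof}
Theorem~\ref{main} gives a fully faithful functor $i_K:\C_K\to\Perf(Y)$ with $Y$ smooth and projective over $K$. After shrinking $S$, we may assume that $S=\Spec R$ and that $Y$ extends to a smooth projective morphism $\mathcal{Y}\to S$.

For any $\E\in\ST_R$, the category $\E\otimes_RK$ is the filtered colimit of the categories $\E\otimes_RR[1/g]$ with $g\ne0$. Since $\C$ is dualizable over $R$, the category
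\[
\Fun_R(\C,\Perf(\mathcal{Y}))\simeq\C^{op}\otimes_R\Perf(\mathcal{Y})
\]
commutes with base change. So after shrinking again, $i_K$ extends to an $R$-linear functor $i:\C\to\Perf(\mathcal{Y})$.

Both categories are smooth and proper over $R$. Hence $i$ has $R$-linear left and right adjoints, and they commute with base change. The cone of the unit $\id\to i^Ri$ is an object of $\C^{op}\otimes_R\C$ which vanishes over $K$. It therefore vanishes over a dense open $S'$. This proves (1).

The $D$-module $\Omega^\circ$ is obtained by applying a fixed sequence of functors to the Hochschild homology over $\mathbb{C}$, viewed as an $S^1$-equivariant complex on the loop space of the base. That complex is functorial in the linear category \cite[Section 4.2]{Iw}. So the retraction $i^Ri\simeq\id$ gives (2).

Assertion (3) follows from (1), the result of Perry recalled above, and Deligne's semisimplicity theorem \cite[4.2.6]{De}.
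\end{proof}

\begin{thebibliography}{99}

\bibitem{Al}
J. Alper, Good moduli spaces for Artin stacks, Ann. Inst. Fourier 63 (2013), 2349--2402.

\bibitem{BLS}
D. Bergh, V. A. Lunts and O. M. Schn\"urer, Geometricity for derived categories of algebraic stacks, Selecta Math. 22 (2016), 2535--2568.

\bibitem{Bl}
A. Blanc, Topological K-theory of complex noncommutative spaces, Compos. Math. 152 (2016), 489--555.

\bibitem{Bo}
M. V. Bondarko, Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general), J. K-Theory 6 (2010), 387--504.

\bibitem{CT}
D.-C. Cisinski and G. Tabuada, Symmetric monoidal structure on non-commutative motives, J. K-Theory 9 (2012), 201--268.

\bibitem{De}
P. Deligne, Th\'eorie de Hodge II, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{DG}
V. Drinfeld and D. Gaitsgory, On some finiteness questions for algebraic stacks, Geom. Funct. Anal. 23 (2013), 149--294.

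\bibitem{Ef1}
A. I. Efimov, Homotopy finiteness of some DG categories from algebraic geometry, J. Eur. Math. Soc. 22 (2020), 2879--2942.

\bibitem{Ef2}
A. I. Efimov, Wall finiteness obstruction for DG categories, preprint, 2023.

\bibitem{ELS}
A. Elagin, V. A. Lunts and O. M. Schn\"urer, Smoothness of derived categories of algebras, Mosc. Math. J. 20 (2020), 277--309.

\bibitem{Get}
E. Getzler, Cartan homotopy formulas and the Gauss--Manin connection in cyclic homology, Israel Math. Conf. Proc. 7 (1993), 65--78.

\bibitem{Iw}
I. Iwanari, On D-modules of categories I, arXiv preprint, 2021.

\bibitem{LMB}
G. Laumon and L. Moret-Bailly, Champs alg\'ebriques, Springer, 2000.

\bibitem{Or}
D. Orlov, Smooth and proper noncommutative schemes and gluing of DG categories, Adv. Math. 302 (2016), 59--105.

\bibitem{PT}
T. P\u{a}durariu and Y. Toda, Quasi-BPS categories for K3 surfaces, arXiv:2309.08437.

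\bibitem{Per}
A. Perry, The integral Hodge conjecture for two-dimensional Calabi--Yau categories, Compos. Math. 158 (2022), 287--333.

\bibitem{Stacks}
The Stacks Project Authors, The Stacks Project.

\bibitem{Th}
R. W. Thomason, The classification of triangulated subcategories, Compositio Math. 105 (1997), 1--27.

\bibitem{TV}
B. To\"en and M. Vaqui\'e, Moduli of objects in dg-categories, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 387--444.

\end{thebibliography}
\end{document}
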